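\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\mP{{\mathbb P}}
\def\mQ{{\mathbb Q}}
\def\mC{{\mathbb C}}
\def\mZ{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\cM{{\mathcal M}}
\def\cX{{\mathcal X}}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Simply connected surfaces of general type with $p_g=0$]
{Simply connected surfaces of general type with $p_g=0$
and $1\le K^2\le 9$ in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14J29; Secondary 14G17, 14J10}
\keywords{Surface of general type, fake projective plane,
quotient by a vector field, $\mQ$-Gorenstein smoothing}

\begin{abstract}
Over any algebraically closed field of characteristic $2$ we construct
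simply connected minimal surfaces of general type with $p_g=q=0$ for
every possible value $1\le K^2\le 9$. Those with $K^2=9$ are simply
connected fake projective planes, and they have $20$ moduli. Over $\mC$
we show that the moduli space of simply connected minimal surfaces of
general type with $p_g=0$ and $K^2=4$ is reducible.
\end{abstract}

\maketitle

\section{Introduction}

A smooth projective rational surface is simply connected and has
$p_g=q=0$. It is an old problem to decide which surfaces of general type
share these properties. In every characteristic, a minimal surface of
general type with $p_g=0$ satisfies
\[ 1\le K^2\le 9; \]
see \cite[Proposition~8.9]{Li}. So the first question is which of these
nine values are taken by simply connected surfaces.

Over $\mC$ the value $1$ was obtained by Barlow~\cite{B}, the value $2$
by Y.~Lee and J.~Park~\cite{LP}, and the values $3$ and $4$ by H.~Park,
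J.~Park and D.~Shin~\cite{PPS3,PPS4}. Recently Szab\'o, with the help of
computer calculations, found further examples with $K^2=4$
\cite{Sz1,Sz2} and reached $K^2=5$ and $6$ \cite{Sz2}. For $K^2=8$ there
are examples with finite nontrivial fundamental group \cite{BR,Sz2},
and $K^2=9$ is excluded by Yau's theorem~\cite{Y}. In positive
characteristic, \emph{simply connected} means that the \'etale
fundamental group is trivial, and we put $q=h^1(\cO)$. Lee and
Nakayama~\cite{LN} constructed simply connected examples with
$1\le K^2\le4$ in odd characteristic and with $1\le K^2\le 3$ in
characteristic $2$.

In this paper we settle the question in characteristic $2$. We start
with a del Pezzo surface $Y$ of degree $d$ and an inseparable double
cover $Z\to Y$ with trivial dualizing sheaf, defined by a curve
$B\in|-2K_Y|$. We write down a second foliation on $Z$, whose quotient
$S$ is smooth. The classes $K_S$ and $-K_Y$ have the same pullback to
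$Z$, so $K_S$ is ample and $K_S^2=d$. The essential point is that
$p_g(S)$ is controlled by the Cartier operator of $B$, and vanishes when
$B$ is ordinary. This gives our main result.

\begin{theorem}\label{thm-main}
Let $k$ be an algebraically closed field of characteristic $2$. For
every integer $d$ with $1\le d\le 9$ there is a simply connected smooth
projective surface over $k$ with ample canonical class, $p_g=q=0$ and
$K^2=d$. For $d=9$ there is a family of such surfaces with $20$ moduli.
\end{theorem}

The range of $d$ is optimal. The case $d=9$ shows that in characteristic
$2$ a simply connected surface with $p_g=q=0$ and the Betti numbers of
$\mP^2$ need not be $\mP^2$.

The method has a history. Inseparable double covers with trivial
dualizing sheaf come from the work of Bombieri and Mumford on Enriques
surfaces~\cite{BM}. Their use for surfaces of general type is due to
Ekedahl, who constructed surfaces in characteristic $2$ with
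$\chi(\cO)=1$ and $H^1(\omega^{-1})\neq0$
\cite[Proposition~I.2.14]{E}; as far as we recall, his examples already
take all the values $1\le K^2\le 9$. Our surfaces are of his type.
However, $\chi(\cO)=1$ does not imply $p_g=0$ for such surfaces. What we
add is an explicit foliation for which $p_g$ can be computed and made to
vanish, together with the count of moduli.

We have not been able to decide whether $K^2=7$ or $8$ occurs over
$\mC$. There we strengthen the theorem of~\cite{PPS4} in another
direction. Both \cite[\S3]{PPS4} and \cite{Sz1} ask how the known
examples with $K^2=4$ are related by deformation. Using one of the
surfaces of~\cite{Sz2} as input, we prove the following in
\S\ref{section:complex}.

\begin{theorem}\label{thm-complex}
The moduli space of simply connected minimal complex surfaces of general
type with $p_g=0$ and $K^2=4$ has at least two irreducible components.
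\end{theorem}

\begin{remark}
Like classical Enriques surfaces in characteristic $2$, the surfaces of
Theorem~\ref{thm-main} carry nontrivial $\mu_2$-torsors, although they
have no nontrivial \'etale covers; see the end of
\S\ref{section:main}. Theorem~\ref{thm-complex} does not assert that the
moduli space is disconnected.
\end{remark}

\section{Main construction}\label{section:main}

In this section and the next, $k$ is algebraically closed of
characteristic $2$. Let $Y$ be a smooth del Pezzo surface of degree $d$
over $k$, and put $L=\omega_Y^{-1}$.

By \emph{coordinates} on an open subset of $Y$ we mean regular functions
$x,y$ such that $dx\wedge dy$ has no zeros. Subscripts denote partial
derivatives. We have $\partial_x^2=\partial_y^2=0$. Every $u\in k(Y)$
can be written as $u_0^2+u_1^2x+u_2^2y+u_3^2xy$, so $u_{xy}=u_3^2$ is a
square. The Cartier operator on rational $2$-forms is
\[ C(u\,dx\wedge dy)=\sqrt{u_{xy}}\;dx\wedge dy, \]
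and it is independent of the coordinates \cite[\S1.3]{BK}. In other
words, if $x',y'$ are other coordinates and
$dx'\wedge dy'=J\,dx\wedge dy$, then
\begin{equation}\label{eq:cartier}
 (Ju)_{xy}=J^2u_{x'y'}\qquad\text{for all } u\in k(Y).
\end{equation}
We trivialize $L$ by $\theta=(dx\wedge dy)^{-1}$, and we use the same
letter for a section of $L^m$ and for its coefficient with respect to
$\theta^m$.

Let $0\ne f\in H^0(Y,L^2)$ and let $B$ be its divisor. The transition
functions of $L^2$ are squares, so $df$ is a global section of
$\Omega^1_Y\otimes L^2$. We call $f$ \emph{admissible} if
\begin{enumerate}
\item[(A1)] $df$ has only finitely many zeros;
\item[(A2)] $B$ is smooth, that is, $f$ and $df$ have no common zero;
\item[(A3)] Frobenius acts bijectively on $H^1(B,\cO_B)$.
\end{enumerate}
We show in \S\ref{section:examples} that there are admissible sections
in every degree $d$. Fix one for now.

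Let $V$ be the total space of $L$, with fiber coordinate $w$, and put
\[ Z=\{w^2=f\}\subset V. \]
The map $Z\to Y$ is finite and purely inseparable of degree $2$. By
(A1), $Z$ is a hypersurface with finitely many singular points, so it is
a normal projective surface. Write $L_Z$ for the pullback of $L$. The
direct image of $\cO_Z$ on $Y$ is $\cO_Y\oplus L^{-1}$, and by
adjunction $\omega_Z$ is the pullback of $\omega_Y\otimes L$. Hence
\begin{equation}\label{eq:Z}
 \omega_Z\cong\cO_Z,\qquad \chi(\cO_Z)=2,\qquad
 H^0(Z,L_Z)=H^0(Y,L)\oplus kw .
\end{equation}

For $\alpha\in k$ consider, over each coordinate chart, the vector field
\begin{equation}\label{eq:delta}
 \delta=f_y\,\partial_x+f_x\,\partial_y+(f_{xy}w+\alpha w^2)\,\partial_w
\end{equation}
on $V$.

\begin{lemma}\label{lem:delta}
The local sections $\delta\otimes\theta$ glue to a global section of
$T_V\otimes L$. Moreover $\delta(w^2+f)=0$ and $\delta^2=f_{xy}\delta$.
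\end{lemma}

\begin{proof}
In coordinates $x',y'$ as above we have $\theta=J\theta'$, $w'=Jw$ and
$f'=J^2f$. We must show that $\delta'=J\delta$. For a function $u$ on
$Y$ we have $\delta(u)=(df\wedge du)/(dx\wedge dy)$, and so
$\delta'(u)=J\delta(u)$. Taking $u=1$ in \eqref{eq:cartier} gives
$J_{xy}=0$. Taking $u=f$ then gives
\[ f'_{x'y'}=J^2f_{x'y'}=(Jf)_{xy}=\delta(J)+Jf_{xy}. \]
Therefore
\[ J\delta(w')=J\bigl(\delta(J)w+Jf_{xy}w+\alpha Jw^2\bigr)
   =f'_{x'y'}w'+\alpha w'^2=\delta'(w'), \]
which proves the first assertion.

Next, $\delta(w^2+f)=2f_xf_y=0$. Finally $\delta^2$ is a derivation, so
it suffices to evaluate it on $x$, $y$ and $w$. We have
$\delta^2(x)=\delta(f_y)=f_{xy}f_y$ and $\delta^2(y)=f_{xy}f_x$. Since
$f_{xy}$ and $\alpha w^2$ are squares, $\delta^2(w)=f_{xy}\delta(w)$.
\end{proof}

A zero of $\delta$ on $Z$ must lie over a zero of $df$. There are
finitely many such points, and $w\ne0$ at each of them by (A2). Each is
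therefore a zero of $\delta$ for exactly one value of $\alpha$.
\emph{We fix $\alpha\neq0$ such that $\delta$ has no zero on $Z$.}

By Lemma~\ref{lem:delta}, $a\mapsto\delta(a)\theta$ is a derivation
$\cO_Z\to L_Z$. Its kernel is a sheaf of $k$-algebras containing all
squares. It is therefore the structure sheaf of an integral surface $S$
with the same underlying space as $Z$. This surface is finite over the
Frobenius twist of $Z$, hence projective. The natural map
$\pi\colon Z\to S$ is finite and purely inseparable.

\begin{proposition}\label{prop:smooth}
$S$ is smooth, and $\pi$ is flat of degree $2$.
\end{proposition}

\begin{proof}
Let $z\in Z$ be a closed point, and let $A=\cO_{V,z}$ with maximal ideal
$\mathfrak m$. Choose $t\in A$ such that $\delta(t)$ is a unit, and put
$\partial=\delta(t)^{-1}\delta$. By Lemma~\ref{lem:delta}, $\partial^2$
is a multiple of $\partial$. It kills $t$, so $\partial^2=0$. Let
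$A_0\subset A$ be the kernel of $\partial$. It is a noetherian local
ring, with maximal ideal $\mathfrak m_0=\mathfrak m\cap A_0$. The
identity $a=\partial(at)+\partial(a)t$ shows that
\[ A=A_0\oplus A_0t . \]
Since $A$ is regular and flat over $A_0$, the ring $A_0$ is regular
\cite[Theorem~23.7]{M}.

The equation $h=w^2+f$ of $Z$ lies in $A_0$. It follows that
\begin{equation}\label{eq:basis}
 \cO_{S,\pi(z)}=A_0/hA_0,\qquad
 \cO_{Z,z}=\cO_{S,\pi(z)}\oplus\cO_{S,\pi(z)}\,t .
\end{equation}
It remains to check that $h\notin\mathfrak m_0^2$. Let $P\in Y$ be the
image of $z$. If $df(P)\neq0$, then $h\notin\mathfrak m^2$ and we are
done.

Suppose that $df(P)=0$, and let $\ell$ be the fiber of $V$ over $P$. By
\eqref{eq:delta}, $\delta$ is tangent to $\ell$, and near $z$ it
restricts to a unit times $\partial_w$. So the restriction to $\ell$ of
an element of $\mathfrak m_0$ has derivative zero, and vanishes at $z$
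to order at least $2$. Elements of $\mathfrak m_0^2$ then vanish on
$\ell$ to order at least $4$. But $h|_\ell=(w+w(z))^2$ vanishes to order
exactly $2$.
\end{proof}

Let $M\subset\pi_*L_Z$ be the image of the derivation
$a\mapsto\delta(a)\theta$, so that we have an exact sequence
\begin{equation}\label{eq:M}
 0\to\cO_S\to\pi_*\cO_Z\to M\to0 .
\end{equation}
By \eqref{eq:basis}, $M$ is a line bundle with local generator
$\delta(t)\theta$. This element also generates $L_Z$. Hence
$\pi^*M\cong L_Z$.

\begin{proposition}\label{prop:K}
$K_S$ is numerically equivalent to $M$. It is ample, $K_S^2=d$, and
$\chi(\cO_S)=\chi(M)=1$.
\end{proposition}

\begin{proof}
By \eqref{eq:Z} and duality for the finite flat map $\pi$,
\[ \pi_*\cO_Z\cong\pi_*\omega_Z\cong(\pi_*\cO_Z)^\vee\otimes\omega_S . \]
Taking determinants and using \eqref{eq:M}, we get
$M\cong M^{-1}\otimes\omega_S^2$. This proves the first assertion. Since
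$\pi^*M\cong L_Z$ is ample, so are $M$ and $K_S$. Also
$2K_S^2=(L_Z\cdot L_Z)=2d$. By Riemann--Roch, $\chi(M)=\chi(\cO_S)$, and
by \eqref{eq:M} the sum of these two numbers is $\chi(\cO_Z)=2$.
\end{proof}

\begin{proposition}\label{prop:pg}
$M\cong\omega_S$ and $p_g(S)=q(S)=0$.
\end{proposition}

\begin{proof}
For a local section $a$ of $L_Z$ put $D(a)=\delta(a)+f_{xy}a$. Since
$\delta^2=f_{xy}\delta$, the operator $D$ kills $M$. By \eqref{eq:Z} a
global section of $L_Z$ has the form $c+\beta w$ with $c\in H^0(Y,L)$
and $\beta\in k$. We have $(cf)_{xy}=c_{xy}f+\delta(c)+f_{xy}c$ and
$D(w)=\alpha w^2=\alpha f$. Therefore
\begin{equation}\label{eq:D}
 D(c+\beta w)=(cf)_{xy}+(c_{xy}+\alpha\beta)f .
\end{equation}
Suppose that this is zero. Both $(cf)_{xy}$ and $c_{xy}+\alpha\beta$ are
squares in $k(Y)$, while $f$ is not a square because $df\neq0$. Hence
\[ (cf)_{xy}=0\qquad\text{and}\qquad c_{xy}=\alpha\beta . \]

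Consider the form $\eta=(c/f)\,dx\wedge dy\in H^0(Y,\omega_Y(B))$. Since
$(c/f)_{xy}=(cf)_{xy}/f^2$, we have $C(\eta)=0$. The residue along the
smooth curve $B$ commutes with the Cartier operators. Indeed, if
$B=\{y=0\}$ locally, then
\[ C\Bigl(u\,dx\wedge\frac{dy}{y}\Bigr)
   =\sqrt{u_x+yu_{xy}}\;dx\wedge\frac{dy}{y}, \]
and on $B$ we have $C(u\,dx)=\sqrt{u_x}\,dx$. The Cartier operator on
$H^0(B,\omega_B)$ is Serre dual to Frobenius on $H^1(B,\cO_B)$, so it is
injective by (A3). Thus $\eta$ has residue zero, and
$\eta\in H^0(Y,\omega_Y)=0$. So $c=0$, and then $\beta=0$ because
$\alpha\neq0$.

We have shown that $D$ is injective on $H^0(Z,L_Z)$. In particular
$H^0(S,M)=0$. As $\chi(M)=1$, this forces $H^2(S,M)\ne0$. By Serre
duality the numerically trivial line bundle $\omega_S\otimes M^{-1}$ has
a nonzero section, so it is trivial. Hence $p_g(S)=h^0(M)=0$, and
$\chi(\cO_S)=1$ gives $q(S)=0$.
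\end{proof}

\begin{proposition}\label{prop:pi1}
$S$ is simply connected.
\end{proposition}

\begin{proof}
The maps $Z\to S$ and $Z\to Y$ are finite, surjective and radicial. Such
maps induce isomorphisms of \'etale fundamental groups
\cite[IX, 4.10]{SGA}. The smooth projective rational surface $Y$ is
simply connected \cite[XI, 1.2]{SGA}.
\end{proof}

\begin{remark}
1. The term $\alpha w^2$ in \eqref{eq:delta} is essential. If $\alpha=0$
and $\delta$ has no zero on $Z$, then Propositions~\ref{prop:smooth},
\ref{prop:K} and \ref{prop:pi1} still hold. But now $w$ is a section of
$M=\ker D$, and \eqref{eq:M} gives $p_g(S)=q(S)>0$.

2. We have $(\delta+\alpha w)^2=f_{xy}(\delta+\alpha w)$. By Cartier
descent, the kernel of $\delta+\alpha w\colon\cO_Z\to L_Z$ is a line
bundle on $S$ with trivial pullback to $Z$. It has no nonzero global
section, so it has order $2$. This gives a nontrivial $\mu_2$-torsor
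over $S$.
\end{remark}

\section{Examples for all values of $K^2$}\label{section:examples}

In this section we produce admissible sections, and we count moduli when
$d=9$.

\subsection*{Construction}

We begin with a pencil of cubics.

\begin{lemma}\label{lem:cubics}
There are two smooth ordinary cubics $E_1,E_2\subset\mP^2$ which meet
transversally in nine points $P_1,\dots,P_9$, such that the blow-up of
$P_1,\dots,P_8$ is a del Pezzo surface.
\end{lemma}

\begin{proof}
Let $U\subset(\mP^2)^8$ be the open set of $8$-tuples of distinct points
which impose independent conditions on cubics. The pairs of cubic forms
vanishing on a tuple of $U$ form a vector bundle over $U$, whose total
space is irreducible. That the eight points are in general position is a
nonempty open condition on this space. That the two cubics are smooth,
ordinary and transversal is also an open condition, and it suffices to
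show that it is nonempty.

Smooth ordinary cubics form a nonempty open set of all cubics. Let $E_1$
be one of them and let $E_2$ be general. They are transversal by
Bertini's theorem. Any eight of their common points belong to $U$,
because a line bundle of degree $1$ on $E_1$ has $h^0=1$.
\end{proof}

\begin{proposition}\label{prop:exist}
Let $1\le d\le9$ and let $Y$ be the blow-up of $\mP^2$ at
$P_1,\dots,P_{9-d}$. Then $Y$ is a del Pezzo surface of degree $d$, and
a general $f\in H^0(Y,L^2)$ is admissible.
\end{proposition}

\begin{proof}
The points are in general position, so $Y$ is del Pezzo. Conditions (A1)
and (A2) are open in $f$, since $Y$ is proper. So is (A3): under the
isomorphism $H^1(B,\cO_B)\cong H^2(Y,L^{-2})$, Frobenius becomes the map
$\xi\mapsto f\xi^2$, whose matrix depends linearly on $f$. It therefore
suffices to satisfy the three conditions one at a time.

The proper transforms of $E_1$ and $E_2$ are the divisors of sections
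$c_1,c_2\in H^0(Y,L)$, and they meet transversally in $d$ points. Put
$f_0=c_1c_2$. For its divisor $B_0$ there is an exact sequence,
compatible with Frobenius,
\[ 0\to k^d/k\to H^1(\cO_{B_0})\to
   H^1(\cO_{E_1})\oplus H^1(\cO_{E_2})\to0 . \]
Frobenius is bijective on the two outer terms, so $f_0$ satisfies (A3).

Away from the $d$ base points, the zeros of $df_0=c_1dc_2+c_2dc_1$ are
the singular points of the members of the pencil spanned by $c_1$ and
$c_2$. These members are images of anticanonical curves on a del Pezzo
surface of degree $1$, so they are integral. Only finitely many of them
are singular, because $E_1$ is smooth. So $f_0$ satisfies (A1).

Finally, $|L|$ has finitely many base points and $|L^2|$ has none
\cite[\S III.3]{Ko}. Choose $f$ which satisfies (A1) and is nonzero at
the base points of $|L|$. For general $c\in H^0(Y,L)$ the section
$f+c^2$ is nonzero at each of the finitely many zeros of
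$d(f+c^2)=df$. It therefore satisfies (A2).
\end{proof}

\subsection*{Moduli for $K^2=9$}

Now let $Y=\mP^2$, so that $L=\cO(3)$. The pairs $(f,\alpha)$ allowed in
\S\ref{section:main} form a nonempty open subset $T$ of
$H^0(\mP^2,\cO(6))\times k$, and $\dim T=29$. Write $S(f,\alpha)$ for
the resulting surface. The $9$-dimensional group
$\mathrm{PGL}_3\times\mathbb G_m$ acts on $T$ without changing the
isomorphism class of $S(f,\alpha)$. Here $\lambda\in\mathbb G_m$
rescales $w$, and sends $(f,\alpha)$ to $(\lambda^2f,\lambda\alpha)$.

\begin{proposition}\label{prop:moduli}
Each isomorphism class of surfaces $S(f,\alpha)$ comes from only
finitely many orbits of $\mathrm{PGL}_3\times\mathbb G_m$ in $T$.
\end{proposition}

\begin{proof}
We first recover $Z$ from $S=S(f,\alpha)$. The sections of
$\omega_S^2\cong M^2$ are the sections of $L_Z^2$ killed by $\delta$. A
section of $L_Z^2$ has the form $s+cw$ with $s\in H^0(Y,L^2)$ and
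$c\in H^0(Y,L)$, and
\[ \delta(s+cw)=\delta(s)+\alpha cf+D(c)\,w . \]
If this vanishes then $D(c)=0$, so $c=0$ by the proof of
Proposition~\ref{prop:pg}, and $\delta(s)=0$. The kernel of $\delta$ on
$k(Y)$ is a proper subfield containing $k(Y)^2(f)=k(Z)^2$. The latter
has index $2$ in $k(Y)$, so it is the whole kernel. Thus the ratios of
bicanonical sections lie in $k(Z)^2$. They generate this field, since
the square of every section of $L_Z$ is bicanonical. So $S$ determines
$k(Z)$, and $Z$ is the normalization of $S$ in this field.

Consequently an isomorphism $S(f,\alpha)\to S(f',\alpha')$ lifts to an
isomorphism $Z\to Z'$. The lift preserves $\cO_Z(3)=\pi^*\omega_S$.
Since $Z$ is simply connected, $\operatorname{Pic}Z$ has no $3$-torsion,
so the lift also preserves $\cO_Z(1)$. As
$H^0(Z,\cO_Z(1))=H^0(\mP^2,\cO(1))$, it covers an automorphism of
$\mP^2$. After moving $(f',\alpha')$ in its orbit, we may assume that
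this automorphism is the identity and that
\[ w'=w+c,\qquad f'=f+c^2,\qquad c\in H^0(Y,L). \]

The derivations $\delta$ and $\delta'$ of $k(Z)$ have the same kernel,
so they are proportional. They agree and are nonzero on $k(Y)$, so they
are equal. Hence $D(w+c)=\alpha'(f+c^2)$. By \eqref{eq:D}, and since $f$
is not a square,
\[ (cf)_{xy}=\alpha'c^2,\qquad c_{xy}=\alpha+\alpha' . \]
Put $c_0=\alpha'c$. The first equation says that the form
$(c_0/f)\,dx\wedge dy$ is fixed by $C$. The semilinear operator $C$ has
only finitely many fixed vectors in $H^0(Y,\omega_Y(B))$, so there are
finitely many possibilities for $c_0$. The second equation reads
$\alpha'^2+\alpha\alpha'=(c_0)_{xy}$. It leaves at most two values of
$\alpha'$ for each $c_0$, and $c_0$ and $\alpha'\ne0$ determine $f'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Apply the construction of \S\ref{section:main} to a section given by
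Proposition~\ref{prop:exist}. The surface $S$ has the required
properties by Propositions~\ref{prop:smooth}--\ref{prop:pi1}. For $d=9$
the number of moduli is $29-9=20$ by Proposition~\ref{prop:moduli},
since a smooth plane sextic has a finite automorphism group.
\end{proof}

\section{Complex surfaces with $K^2=4$}\label{section:complex}

In this section we work over $\mC$ and prove
Theorem~\ref{thm-complex}. Let $\cM$ be the moduli space of canonical
models of simply connected minimal surfaces of general type with $p_g=0$
and $K^2=4$. Let $\cM^\sigma\subset\cM$ be the constructible set of
those which admit an involution with finitely many fixed points. We use
two known surfaces.

\begin{enumerate}
\item[(a)] \cite[\S\S2--4]{PPS4} There is a normal projective surface
$X$ with $K_X$ ample and $H^2(X,T_X)=0$, whose only singular point $P$
has type $\frac1{n^2}(1,na-1)$ with $(n,a)=(252,145)$. It has a
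$\mQ$-Gorenstein smoothing whose general fiber $X_t$ lies in $\cM$.
\item[(b)] \cite[\S6.5]{Sz2} There is a canonical model $W$ with $p_g=0$,
$K^2=1$ and singularities $A_7+A_1$, and a cyclic cover $X'\to W$ of
degree $4$, \'etale over the smooth locus, with $[X']\in\cM$. The
surface $X'$ has one node over the $A_7$ point and two smooth points
over the $A_1$ point.
\end{enumerate}

By semicontinuity $H^2(X_t,T_{X_t})=0$ for small $t\neq0$. Indeed,
nonzero sections of $\Omega^1_{X_t}\otimes\omega_{X_t}$ would specialize
to a nonzero element of
$\operatorname{Hom}(T_X,\omega_X)=H^2(X,T_X)^\vee$. So these $X_t$ lie
on a unique irreducible component $\cM_1$ of $\cM$, and
$\dim\cM_1=10\chi-2K^2=2$.

\begin{proposition}\label{prop:noinv}
$\cM^\sigma\cap\cM_1$ has dimension at most $1$.
\end{proposition}

\begin{proof}
Otherwise this set is dense in $\cM_1$. The closure of $\cM_1$ in the
moduli space of stable surfaces contains $[X]$. Taking a curve through
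$[X]$ and making a base change, we get a $\mQ$-Gorenstein smoothing
$\cX\to\Delta$ of $X$ over a disc, with a fiberwise involution $\sigma$
over $\Delta\setminus\{0\}$ which has finitely many fixed points on each
fiber. By the uniqueness of stable limits \cite{KSB}, $\sigma$ extends
to $\cX$. It fixes $P$.

The index one cover of the germ $(\cX,P)$ is a deformation of
$\{xy=z^n\}$, on which $\mu_n$ acts with weights $(1,-1,a)$
\cite[\S3]{KSB}. This group and the lifts of $\sigma$ form a group $G$
of order $2n$. The lifts preserve the grading of the cover by powers of
the canonical sheaf, so $\mu_n$ is central and $G$ is abelian. Embed the
cover equivariantly as a hypersurface $\{\Phi(x,y,z,t)=0\}$, where $G$
acts diagonally, fixes the parameter $t$ of $\Delta$, and multiplies
$\Phi$ by a character.

As $\mu_n$ acts freely away from the origin, the hypersurface does not
contain the $t$-axis. Hence $\Phi$ is $G$-invariant. The only
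$\mu_n$-invariant quadratic monomial in $x,y,z$ is $xy$. By the
equivariant splitting lemma we may therefore assume that
$\Phi=xy+\varphi(z,t)$, where $\varphi(z,0)$ has order $n$. So every
element of $G$ acts on $(x,y,z)$ as $\diag(\lambda,\lambda^{-1},\nu)$
with $\nu^n=1$.

The character $\nu$ is injective on $\mu_n$. Its kernel in $G$ thus has
order $2$, and is generated by $\diag(-1,-1,1)\notin\mu_n$. Since $n$ is
even and $a$ is odd, $\diag(-1,-1,-1)\in\mu_n$. The product
$\diag(1,1,-1)$ is then a lift of $\sigma$. It fixes the surface
$\{z=0,\ xy+\varphi(0,t)=0\}$, which meets every nearby fiber in a
curve. This contradicts the choice of $\sigma$.
\end{proof}

\begin{proposition}\label{prop:inv}
$\cM^\sigma$ has dimension at least $2$.
\end{proposition}

\begin{proof}
Let $\sigma$ be the involution in the Galois group of $X'\to W$. It has
finitely many fixed points. The quotient $Q=X'/\sigma$ is a canonical
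model with $\chi(\cO_Q)=1$, $K_Q^2=2$ and singularities $A_3+2A_1$. Its
minimal resolution $\widetilde Q$ has five exceptional curves, so
by~\cite{BW}
\[ \chi(T_Q)=\chi(T_{\widetilde Q})+5=(2\cdot2-10)+5=-1 . \]
The map $X'\to Q$ is \'etale in codimension one, so
$H^i(X',T_{X'})^\sigma=H^i(Q,T_Q)$. This space is zero for $i=0$.

Put $\mathbb T^i=\operatorname{Ext}^i(\Omega^1_{X'},\cO_{X'})$. There is
a $\sigma$-equivariant exact sequence
\[ 0\to H^1(T_{X'})\to\mathbb T^1\to\mC\to H^2(T_{X'})\to
   \mathbb T^2\to0, \]
where $\mC$ is the space of first order deformations of the node
$\{xy=z^2\}$. The quotient of the node by $\sigma$ is an $A_3$ point,
with $\sigma$ acting by $(x,y,z)\mapsto(-x,-y,z)$. So $\sigma$ acts
trivially on $\mC$. Taking invariants, we find
\[ \dim(\mathbb T^1)^\sigma-\dim(\mathbb T^2)^\sigma=1-\chi(T_Q)=2 . \]

The fixed locus of $\sigma$ in the Kuranishi space of $X'$ is the zero
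set of a holomorphic map germ
$(\mathbb T^1)^\sigma\to(\mathbb T^2)^\sigma$. It therefore has
dimension at least $2$. Over this locus $\sigma$ acts on the fibers,
still with finitely many fixed points. By simultaneous resolution these
fibers lie in $\cM$, hence in $\cM^\sigma$. The map from the Kuranishi
space to $\cM$ has finite fibers, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-complex}]
By Propositions~\ref{prop:noinv} and \ref{prop:inv}, $\cM^\sigma$ is not
contained in the irreducible component $\cM_1$.
\end{proof}

\end{document}
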